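\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\begin{document}
\title{Exact low-temperature law for the specific heat\\ of the lattice Coulomb glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The half-filled lattice Coulomb glass with uniformly distributed site energies is treated rigorously in the thermodynamic limit. In one to three dimensions and for every disorder strength, we prove that the entropy and the locally averaged specific heat equal $\gamma T+o(T)$ with $\gamma>0$. The coefficient is exactly that of independent two-level clusters, and clusters of arbitrarily many particles contribute to it. Only neutral clusters contribute, and in three dimensions only those without dipole moment. The share of single-particle hops in the specific heat therefore tends to zero in three dimensions. In one and two dimensions it stays strictly below one.
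\end{abstract}

\section{Introduction}

The Coulomb glass describes localised charges which feel both a random potential and their unscreened repulsion. Its best known property is the Coulomb gap (Efros and Shklovskii 1975); for a review see Shklovskii and Efros (1984). Its low-temperature thermodynamics is less well understood, because excitations involving any number of particles can take part.

M\"obius {\sl et al}.\ (2001) simulated the specific heat $c(T)$ in dimensions $d=1,2,3$. In all the lattice cases which they studied, independent single-particle hops (SPHs) account for only a part of $c$. Their data fall faster than linearly as $T$ is lowered, and they asked whether a linear law returns at still lower $T$.

The analytical predictions disagree. For $d=3$, Baranovskii {\sl et al}.\ (1980) argued that the dipole interaction depletes the soft pairs logarithmically, which gives $c\propto T/|\ln T|^{1/2}$; see also Efros {\sl et al}.\ (2011). Efros (2000) proposed $c\propto T^{3/2}$. Mean-field theory gives $c\propto T^d$, but omits the dipoles (M\"uller and Pankov 2007). None of these arguments is rigorous. Independent two-level systems give a linear law (Anderson {\sl et al}.\ 1972, Phillips 1972), and this picture reproduces exact results for the random-field Ising chain (Monthus and Le Doussal 2004). We know of no published justification of it for an interaction of long range.

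The aim of the present work is to determine the leading term of $c(T)$ for the lattice model. We show that $c(T)/T$ converges, give an exact expression for the limit, and prove that it is positive however weak or strong the disorder is (Theorem~1). We also sharpen the main conclusion of M\"obius {\sl et al}.: for $d=3$, multi-particle processes supply asymptotically the whole specific heat (Theorem~2). Nothing is assumed about a glass transition or about uniqueness of the ground state.

Several earlier ideas are used. Thresholds and critical droplets are taken from spin-glass theory (Newman and Stein 2022, and references therein), and joint limits of disorder and configuration from Aizenman and Wehr (1990). The estimates obtained by integrating over one or two site energies resemble those of Wegner (1981) and Minami (1996). The physical mechanism behind our selection rules is the stability argument of Efros and Shklovskii (1975) and Baranovskii {\sl et al}.\ (1980).

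\section{Model}

We consider $N=L^d$ sites forming a cube $\Lambda\subset\ZZ^d\subset\RR^3$, with free boundaries, and
\begin{equation}
H=\sum_x\eps_xn_x+\frac12\sum_{x\ne y}\frac{(n_x-\frac12)(n_y-\frac12)}{|x-y|},\qquad n_x\in\{0,1\}.
\end{equation}
The $\eps_x$ are independent and uniform in $[-B/2,B/2]$, with $B>0$. The ensemble is grand canonical with chemical potential zero, and $\mu$ denotes the Gibbs measure. Let $f_L(T)$ be the disorder-averaged free energy per site.

\begin{lemma}\label{tl}
There is a function $f$ such that $|f_L(T)-f(T)|\le CL^{-1/2}$ for $0\le T\le1$.
\end{lemma}

\begin{proof}
We average over partitions, in the spirit of Conlon {\sl et al}.\ (1988) and Graf and Schenker (1995). Cut space by isotropic Poisson planes, so that points at distance $r$ share a cell with probability $e^{-r/R}$. Let $F(A)$ be the averaged free energy of a set $A$. By particle--hole symmetry, the interaction between cells averages to zero in a product of Gibbs states. Hence $F(\Lambda)\le\sum F(\text{cell}\cap\Lambda)$.

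The kernel $(1-e^{-r/R})/r$ is positive definite and equals $1/R$ at $r=0$. So dropping the interaction between cells raises $H$ by at most $N/8R$ on average. With subadditivity of the entropy this gives $\EE\sum F(\text{cell}\cap\Lambda)\le F(\Lambda)+N/8R$. The same kernel with $R=1$ shows that $|F(A)|\le C|A|$.

The cell $A_0$ containing a given site has mean diameter $O(R)$. Thus $f_L=\EE[F(A_0)/|A_0|]+O(1/R+R/L)$. Take $R=\sqrt L$ to compare $f_L$ with all $f_{L'}$, $L'\ge L$.
\end{proof}

Entropy and energy per site are $s=-f'$ and $e=f+Ts$, with either one-sided derivative. Since phase transitions are not excluded, we define the specific heat as a local average,
\begin{equation}\label{cdef}
c(T)=\frac{e(T+\nu T)-e(T-\nu T)}{2\nu T},
\end{equation}
where $\nu\in(0,1)$ is fixed and may be arbitrarily small.

A \emph{move} is a finitely supported function $q:\ZZ^d\to\{0,\pm1\}$. It is \emph{admissible} if $n+q$ is again a configuration. It has $|q|$ sites, charge $Q(q)=\sum q_x$ and dipole moment $\sum xq_x$. Its translate by $y$ is $\tau_yq$, and its potential is $Vq(y)=\sum_{x\ne y}q_x/|x-y|$. Its energy is
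\begin{equation}\label{om}
\omega_q=\sum_xq_x\Bigl(\eps_x+\varphi_x+\tfrac12Vq(x)\Bigr),\qquad
\varphi_x=\sum_{y\ne x}\frac{n_y-\frac12}{|x-y|}.
\end{equation}
We put $\omega_q=\infty$ if $q$ is not admissible.

The potential of a non-zero finite set of charges is analytic away from its poles. Its multipole expansion on $\RR^d$ therefore has a leading term $|y|^{-1-l}Y(y/|y|)$, with $Y$ a non-zero homogeneous polynomial of degree $l$. In particular, the potential vanishes only on a set of sites of density zero.

An SPH is a neutral two-site move of any length, or a one-site move (exchange with the reservoir). Independent hops cannot share a site. We give the SPH approximation its largest possible value,
\begin{equation}
c_{\rm SPH}(T)=\limsup_{L\to\infty}\frac1N\,\EE\max\sum_qc_2(\omega_q/T),\qquad c_2(x)=\frac{x^2e^x}{(1+e^x)^2}.
\end{equation}
The maximum runs over all families of disjoint SPHs from the ground state.

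\section{Method}

We first need two facts from electrostatics. Spread each charge over a sphere of radius $1/4$, so that a unit charge has potential $v(r)=1/\max(|r|,1/4)$.

\begin{lemma}\label{max}
Let $z_x=\pm1$ on a finite set of sites, and suppose that $z_xVz(x)\le m$ at each of them, with $m\ge0$. Then $|v*z|\le m+11$ on $\RR^3$.
\end{lemma}

\begin{proof}
A positive maximum $S$ of $v*z$ is attained on the sphere of a positive charge, say at $x$. The function $S-v*z+v(\cdot-x)$ is positive and harmonic within distance $3/4$ of $x$. It equals $4$ at the maximum point. By Harnack's inequality its value $S-Vz(x)$ at the centre is at most $32/3$. The minimum is treated in the same way.
\end{proof}

For a bounded $z$ on all of $\ZZ^d$, a \emph{potential of $z$} is a continuous solution $\Psi$ of Poisson's equation for the spread charges. Two bounded potentials of $z$ differ by a constant, by Liouville's theorem. With $\psi_x=\Psi(x)-4z_x$, the interaction of a finite set $A$ with its complement is
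\[
I(A)=\sum_{x\in A}z_x\Bigl(\psi_x-\sum_{y\in A\setminus\{x\}}\frac{z_y}{|x-y|}\Bigr).
\]

\begin{lemma}\label{ball}
Let $z$ and its potential be bounded, and let $\eta>0$. There is a radius $\rho$ such that the sets $A_w=\{x\in\ZZ^d:|x-w|<\rho\}$ satisfy
\[
\Bigl|\int_{[-\ell,\ell]^3}I(A_w)\,dw\Bigr|\le\eta\int_{[-\ell,\ell]^3}|A_w|\,dw\qquad\text{for all large }\ell .
\]
\end{lemma}

\begin{proof}
Two balls of radius $\rho$ at distance $r\le2\rho$ overlap in the fraction $\chi(r)=1-3r/4\rho+r^3/16\rho^3$; put $\chi=0$ beyond. The function $(1-\chi)/r$ is the potential of a uniformly charged ball of radius $2\rho$. Hence the bracket in $I(A_w)$, averaged over $|w-x|<\rho$, is
\begin{equation}\label{av}
\psi_x-\sum_{y\ne x}z_y\frac{\chi(|x-y|)}{|x-y|}=\bar\Psi(x)-\frac{3z_x}{4\rho}.
\end{equation}
Here $\bar\Psi(x)$ is the mean of the point-charge potential over the ball of radius $2\rho$ about $x$. That potential is bounded in $L^1$ on unit cubes. Thus $|\bar\Psi|\le C$ and $|\bar\Psi(x)-\bar\Psi(x')|\le C|x-x'|/\rho$ for sites $x,x'$ and $\rho\ge1$.

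The sum in (\ref{av}) is therefore bounded uniformly in $\rho$, whereas $\sum_{y\ne0}\chi(|y|)/|y|$ diverges with $\rho$. Averaging over $x$ shows that the mean of $z$ over cubes of side $m$ tends to zero uniformly as $m\to\infty$. Now multiply (\ref{av}) by $z_x$ and sum over such cubes. The result per site is $o_m(1)+O(m/\rho)$, and the boundary of $[-\ell,\ell]^d$ adds $O(\ell^{d-1})$ in total. Choose first $m$ and then $\rho$ large.
\end{proof}

\paragraph{Limit states.}
A \emph{state} is a triple $X=(\eps,n,\Phi)$ on $\ZZ^d$, where $\Phi$ is a potential of $n-\frac12$ and $|\Phi|\le M=B/2+9$. States form a compact space under local convergence. Energies are defined by (\ref{om}) with $\varphi_x=\Phi(x)-4(n_x-\frac12)$. A state is \emph{stable} if all $\omega_q\ge0$.

Take a sequence with $L\to\infty$, $T\to0$ and $T\ln L\to0$. Draw $n$ from $\mu$ and place the origin at a uniformly random site. We shall often use
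\begin{equation}\label{db}
\mu(n+q)=e^{-\omega_q/T}\mu(n),\qquad
\EE\bigl[\mu(n_y=0)\,\mu(n_y=1)\bigr]\le T/B .
\end{equation}
The inequality holds because $\mu(n_y=1)$ is a shifted Fermi function of $\eps_y$. Both relations remain true if other sites are frozen.

By (\ref{db}), all one-site moves cost at least $-1$, except with probability $Ne^{-1/T}\to0$. We call such configurations \emph{regular}. For them Lemma~\ref{max} gives $|v*(n-\frac12)|\le M$, even if the origin is frozen. A subsequence of the laws thus converges to a translation-invariant law $\PP$ on stable states, which we call a \emph{limit state}. Limits of true ground states are included, by letting $T$ vanish fast enough.

Write $\mu(n_0=1)=1/(1+e^{(\eps_0-\theta)/T})$. Draw $n^0$ and $n^1$ independently from the measures $\mu^i=\mu(\cdot\,|\,n_0=i)$. The \emph{threshold} $\theta$, these two configurations and their potentials $\Phi^i$ are independent of $\eps_0$. We include them in the limit. Then
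\begin{equation}\label{cav}
X=X^0\ \text{ if }\eps_0>\theta,\qquad X=X^1\ \text{ if }\eps_0<\theta,\qquad X^i=(\eps,n^i,\Phi^i).
\end{equation}
By (\ref{db}), $\theta$ is bounded, and both $X^i$ are stable when $\eps_0$ is set equal to $\theta$. The difference $D=n^1-n^0$ is the \emph{critical droplet}. It may be infinite.

Let $\mathcal F_y$ denote all the information in $X$ except $\eps_y$. By (\ref{cav}), $\eps_y$ has a conditional density given $\mathcal F_y$.

Let $q_0=1$, and let $a_q\ge0$ be the energy of $q$ in $X^0$ at $\eps_0=\theta$. In $X^0$ we have $\omega_q=a_q+\eps_0-\theta$. Hence the density of states of $q$ at zero energy exists:
\begin{equation}\label{g}
g_q=\lim_{\delta\downarrow0}\frac{\PP(\omega_q<\delta)}{\delta}=\frac1B\,\PP(a_q=0,\ -B/2\le\theta<B/2).
\end{equation}
For $q_0=-1$ the roles of $X^0$ and $X^1$ are exchanged. Clearly $g_q$ is invariant under translation of $q$.

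\begin{lemma}\label{weg}
(a) Almost surely, $a_q=0$ implies $D=q$. (b) For distinct non-zero moves, $\PP(\omega_q<\delta,\ \omega_{q'}<\delta)\le64\,\delta^2/B^2$.
\end{lemma}

\begin{proof}
We work in the finite samples and pass to the limit.

(a) Fix $y\ne0$ and $\eta>0$. Except with probability $4\eta/B$, one of the two values of $n_y$ has $\mu^1$-weight below $e^{-2\eta/T}$. With probability tending to one, $n^1$ avoids this value. So does $n^0+q$ on the event $a_q<\eta$, since $\mu^1(n^0+q)=e^{-a_q/T}\mu^0(n^0)$. Let $\eta\to0$.

(b) Distinct admissible moves have distinct supports. We may assume $x\in\supp q\setminus\supp q'$, and we take $y\in\supp q'$. Then $n$, $n+q$ and $n+q'$ realise three different values of $(n_x,n_y)$. By (\ref{db}), the three constrained free energies lie within $2\delta$ of the lowest one, except with vanishing probability. Their differences are affine in $(\eps_x,\eps_y)$, with unit Jacobian. For each of the four possible triples, $(\eps_x,\eps_y)$ is thus confined to an area of at most $16\delta^2$.
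\end{proof}

By the ergodic theorem, for almost every $X$ the spatial frequency of a given event equals its probability under an ergodic law $\PP_X$. We call such $X$ \emph{typical}. Almost surely, an event which occurs at the origin has positive frequency.

For $q_0=1$ and $\kappa>0$, let $G_\kappa$ be the event that $\PP(\omega_q<\delta\,|\,\mathcal F_0)\ge\kappa\delta$ for all $\delta\le\kappa$.

\begin{lemma}\label{dep}
Fix an open cone and $a>0$. Suppose that $\omega_{\tau_yq}\ge a|y|^{-d}$ for all large $y$ in the cone. Then, almost surely, every $G_\kappa$ has frequency zero.
\end{lemma}

\begin{proof}
Put $\delta_y=a|y|^{-d}$. Restrict $y$ to the cone, to $|y|>r$ with $r$ large, and to a coset of a sublattice so sparse that the $\tau_yq$ are disjoint. Call $y$ soft if $\omega_{\tau_yq}<\delta_y$. Let $Z$ be the event that no $y$ is soft.

The event that no site other than $y$ is soft belongs to $\mathcal F_y$. Therefore
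\[
\PP(y\text{ is the only soft site})\ge\kappa\delta_y\,\PP(Z,\ G_\kappa\text{ holds at }y).
\]
The events on the left are disjoint. Hence $\sum_y\delta_y1\{G_\kappa\text{ holds at }y\}$ is finite almost surely on $Z$, for each coset.

If $G_\kappa$ has positive frequency, the ergodic theorem for the dyadic shells of the cone shows that infinitely many shells add a fixed positive amount to the total of these sums. This is a contradiction.
\end{proof}

\section{Analytical results}

Below, $\sum_{[q]}$ runs over non-zero moves modulo translations, and $1/\infty=0$.

\begin{theorem}
Let $d\in\{1,2,3\}$ and $B>0$. As $T\to0$, both $s(T)/T$ and $c(T)/T$ converge to
\begin{equation}\label{gam}
\gamma=\sup_\PP\gamma(\PP),\qquad
\gamma(\PP)=\frac{\pi^2}6\sum_{[q]}g_q=\frac{\pi^2}{3B}\,\EE\,\frac{1\{|\theta|\le B/2\}}{|D|},
\end{equation}
where the supremum is over limit states. Moreover,
\[
0<\gamma\le\frac{\pi^2}{6B}\quad(d=1,2),\qquad 0<\gamma\le\frac{\pi^2}{12B}\quad(d=3).
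\]
\end{theorem}

\begin{theorem}
For $d=3$, $c_{\rm SPH}(T)/c(T)\to0$ as $T\to0$. For $d=1,2$, $\limsup_{T\to0}c_{\rm SPH}(T)/c(T)<1$.
\end{theorem}

Both theorems rest on two propositions. The first shows that large soft clusters exist.

\begin{proposition}\label{soft}
In every limit state, $g_q>0$ for moves with arbitrarily large $|q|$. Moreover, for almost every $X$, the law of $\varphi_0$ under $\PP_X$ has no atom.
\end{proposition}

\begin{proof}
Bounded disorder cannot force a prescribed configuration. We therefore pin a ground state of the pure model weakly, and build inside it a cluster whose potential is summable.

\emph{Step 1: the states seen in a typical sample.} Say that $\eps$ has \emph{margin $J$} if
\[
|\eps_y|\le B/2-\min\{B/6,\ J(1+|y|)^{-d-1}\}\quad\text{for all }y .
\]
For a given $X$, let $\mathcal S$ be the set of limits of translates of $X$ whose margins tend to infinity. It is a closed, translation-invariant set of stable states.

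Every margin has positive probability, since $|y|^{-d-1}$ is summable. This remains true if finitely many $\eps_y$ are required to be close to given values in $[-B/3,B/3]$. By the ergodic theorem and compactness, almost surely \emph{every} field with $|\eps|\le B/3$ occurs in some member of $\mathcal S$. Fix such an $X$.

Stable states with $\eps\equiv0$ exist by Lemma~\ref{max}. Choose one, $(0,\sigma,\Phi^*)$, in a minimal closed translation-invariant set. The shifts which return it to any given neighbourhood of itself are then relatively dense (Furstenberg 1981). We call them \emph{returns}.

Put $b=B/15$. For $|h|\le5b$ let $\eps^h_x=(1-2\sigma_x)h_x$, so that changing $\sigma_x$ costs an extra $h_x$. Let $\omega^u_p$ be the energy of $p$ with $\eps\equiv0$, configuration $\sigma$ and potential $\Phi^*+u$, where $u$ is a constant. A \emph{pattern} is a finitely supported function $k$ with $|k|<3b$. Define
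\[
E_k(p)=\omega_p^u+\sum_{x\in\supp p}(2b+k_x).
\]

\emph{Step 2: all patterns are realised with one value of $u$.} We claim that there is a $u$ with
\begin{equation}\label{ub}
\omega^u_p\ge-b|p|\quad\text{for all }p,
\end{equation}
such that, for each pattern $k$, $\mathcal S$ contains a state $(\eps^{2b+k},\sigma+p,\Phi^*+u+v*p)$ with $p$ finite. By stability, this $p$ minimises $E_k$.

First let $h=b$ outside a finite set, and put $m=b^{-1}\sum_x(b-h_x)_+$. Copy $h$ to a relatively dense set of widely separated returns, keeping the value $b$ in between. Call the result $\tilde h$. Take a member $(\eps^{\tilde h},n,\Phi)$ of $\mathcal S$, and let $z=n-\sigma$, with potential $\Phi-\Phi^*$.

The move $z1_A$ costs at least $\sum_{A\cap\supp z}\tilde h$ in $(\eps^{\tilde h},\sigma,\Phi^*)$. The reverse move costs at least zero in $(\eps^{\tilde h},n,\Phi)$. By (\ref{om}) the two costs add up to $-I(A)$. Therefore
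\[
b\,|A\cap\supp z|\le\sum_{x\in A}(b-\tilde h_x)_+-I(A).
\]
By Lemma~\ref{ball}, $z$ has on average at most $m$ sites per copy. Some copy thus has at most $m+1$ of them within half the separation distance.

Centre at that copy, and let the separation and the accuracy of the returns increase. By Liouville's theorem we obtain a member $(\eps^h,\sigma+p,\Phi^*+u+v*p)$ of $\mathcal S$ with $|p|\le m+1$ and $|u|\le2M$. Its stability at distant returns gives (\ref{ub}).

Now take finitely many patterns $k^i$. Let $h=2b+\tau_{y_i}k^i$ on large disjoint balls around returns $y_i$, and $h=b$ elsewhere. The number $m$ does not depend on the size of the balls. Centring at each $y_i$ and passing to the limit gives one $u$ which serves all the $k^i$.

Finally, (\ref{ub}) implies
\begin{equation}\label{coer}
E_k(p)\ge b|p|-\|k\|_1 .
\end{equation}
Minimisers thus have bounded size, so the set of $u\in[-2M,2M]$ which satisfy (\ref{ub}) and serve a given pattern is closed. The claim follows by compactness.

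\emph{Step 3: a degenerate cluster with summable potential.} By (\ref{coer}), any sequence of moves of bounded energy has a subsequence which splits into finitely many groups of fixed shape receding from each other. The interactions between groups tend to zero, and a group outside $\supp k$ costs at least $b$. This has two consequences.
\begin{itemize}
\item[(i)] Only finitely many moves lie within $b/2$ of $\inf E_k$.
\item[(ii)] Place finitely many patterns at increasingly separated and accurate returns. Eventually, the moves within $b/4$ of the minimum are sums of translates of the moves in (i). The energies of such sums tend to the sums of the separate energies.
\end{itemize}

Say that $k$ has a \emph{doublet} $q=p_1-p_0$ if $p_0\ne p_1$ are its only minimisers. We first show that doublets exist. Apply Lemma~\ref{ball} to $\sigma-\frac12$ with potential $\Phi^*+u$. It yields a non-empty set $A$ for which reversing all occupations costs $-2I(A)\le b|A|/2$. Hence for some $t<3b$ the pattern $-t1_A$ has at least two minimisers.

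The indicator functions of their supports are the vertices of a polytope. An edge of it contains exactly two of them, as no three vertices of a cube are collinear. A small change of the pattern which selects this edge gives a doublet.

Next we double it. Use $k+\tau_yk$ with $y$ a distant, accurate return, and put $W(y)=\sum_x(\tau_yq)_xVq(x)$. By (ii), the four moves $p_i+\tau_yp_j$, $i,j\in\{0,1\}$, lie a fixed amount below all others. Their energies are
\[
\text{const}+\beta_1i+\beta_2j+W(y)\,ij ,
\]
where $\beta_1$, $\beta_2$ and $W$ are arbitrarily small. Adjust the pattern at one site of each copy of $q$ so that $\beta_1=\beta_2=-W/2$. We obtain the doublet $q-\tau_yq$ if $W(y)>0$, and $q+\tau_yq$ if $W(y)<0$.

$W$ is the potential of the autocorrelation of $q$, so it is non-zero far out in some cone. Every open cone contains distant returns. In the following cases a cone with $W>0$ exists:
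\begin{itemize}
\item if $Q(q)\ne0$, in all directions;
\item if $d=2$ and $q$ is neutral with non-zero dipole moment, perpendicular to that moment;
\item if $d=3$, always, because a spherical harmonic of positive degree takes both signs.
\end{itemize}
Each subtraction removes one more order of multipole moments. After at most $d$ steps, all moments of order less than $d$ vanish, so that
\begin{equation}\label{dec}
Vq(y)=O(|y|^{-d-1}).
\end{equation}
Further steps, of either sign, preserve (\ref{dec}) and make $|q|$ as large as we please.

\emph{Step 4: protection against partial flips.} A part $p$ of $q$, that is a restriction other than $0$ and $q$, may be charged. It could then gain energy from remote rearrangements. We control this by a comparison move.

Call $q$ a \emph{switch} of a state if (\ref{dec}) holds and, for some rational $\alpha<B/12$,
\begin{equation}\label{sw}
\omega_q<\alpha,\qquad\omega_p>\omega_{p'}+2\alpha\quad\text{for each part }p,
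\end{equation}
where $p'$ is some admissible move with $Q(p')=Q(p)$.

To produce a switch, take the pattern of Step 3 and a small $\lambda>0$. In a main copy, raise the cost of changing one site of $q$, relative to $\sigma+p_0$, by $\lambda$. Add one further copy for each part $p$. In it, lower the cost at one site of $p$ by $4\lambda$, and raise it at one site of $q-p$ by $5\lambda$. In every copy $p_0$ is the unique minimiser.

Place the copies as in (ii), and let $p'$ be the translate of $p$ in its own copy. Then $\omega_q=\lambda+o(1)$ and $\omega_p-\omega_{p'}\ge4\lambda-o(1)$. By Step 2, $\mathcal S$ contains a state with a switch. We may assume $0\in\supp q$.

Conditions (\ref{sw}) are open. For fixed $q$, $\alpha$ and partners $p'$, let $\Omega$ be the event that (\ref{sw}) holds and $\eps$ has margin $J$, with $J$ chosen in Step 5. There are countably many such events. Almost every $X$ has a translate in one of them, with $|q|$ as large as desired.

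\emph{Step 5: operating the switch.} Let $\Delta$ be the ball of radius $R$ about the origin, containing $q$ and all $p'$. For $0\le t\le\alpha$ define $\eps'$ as follows:
\begin{itemize}
\item shift $\eps_y$ in the direction favouring $n_y$, by $B/6$ on $\Delta\setminus\supp q$ and by $|Vq(y)|$ outside $\Delta$;
\item shift $\eps_0$ by $t$ in the direction opposing $n_0$.
\end{itemize}
For large $R$, and then large $J$, $\eps'$ stays in $[-B/2,B/2]$ on $\Omega$. Let $U_tX$ have the field $\eps'$, and the configuration $n$ if $\omega_q>t$, or $n+q$ with potential $\Phi+v*q$ if $\omega_q<t$. We claim that
\begin{equation}\label{ac}
\PP(X\in\Omega,\ U_tX\in\cdot\,)\le6\,\PP(\cdot).
\end{equation}

Work in a finite sample. Let $\xi$ be the restriction of $n$ to $\Delta$. Let $Z(\cdot)$ and $Z'(\cdot)$ be the partition functions with $\Delta$ frozen, for $\eps$ and $\eps'$, with energies measured from $n$. By (\ref{db}) we may assume that $n$ is regular and that $\xi$ maximises $Z$.

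Freeze $\Delta$ to $\xi+p$, with $p$ a part of $q$. Regular outer configurations carry at least half of the weight. Let $z$ be the difference between one of them and $n$ outside $\Delta$. Regularity of both gives $z_yVz(y)\le2+|p|$ on $\supp z$. By Lemma~\ref{max}, $v*z$ is bounded independently of $R$.

As $v*z$ is harmonic within distance $R-1$ of the origin, its interaction with the neutral distribution $p-p'$ is at most $C/R$. Hence
\[
Z(\xi+p)\le2e^{-(2\alpha-C/R)/T}Z(\xi+p')\le2e^{-(2\alpha-C/R)/T}Z(\xi).
\]
Put $\zeta=\sum_{y\notin\Delta}|Vq(y)|$, and fix $R$ so that $\zeta+C/R<\alpha$. Then
\[
\frac{Z'(\xi)}{Z(\xi)}\ge e^{-\zeta/T},\qquad
\frac{Z'(\xi+p)}{Z(\xi)}\le2e^{-(\alpha-C/R)/T},\qquad
\frac{Z'(\xi')}{Z(\xi)}\le e^{-(B/6-\alpha)/T},
\]
where $\xi'$ is any configuration differing from $\xi$ off $\supp q$. So the new Gibbs measure $\mu'$ gives $\xi$ and $\xi+q$ together the weight $1-o(1)$.

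In both of these sectors, the net change of field at each outer site favours $n_y$. Thus the conditional probability of the outer part of $n$ is at least $\mu(n)$. The more probable of $n$ and $n+q$ therefore has $\mu'$-weight at least $\mu(n)/3$.

Each of the two branches of $U_t$ is injective and preserves Lebesgue measure in $\eps$. This proves (\ref{ac}) up to $o(1)$. The inequality passes to the limit: (\ref{sw}) is open, $\PP(\omega_q=t)=0$, and the margin condition can be truncated to finitely many sites with uniformly small error.

\emph{Step 6: conclusions.} By (\ref{ac}), $6\PP(\omega_q<\delta)\ge\PP(\Omega,\ t<\omega_q<t+\delta)$. Integrating over $t\in[0,\alpha]$ and letting $\delta\to0$ gives $g_q\ge\PP(\Omega)/6\alpha$. With Step 4 this proves the first assertion.

Also by (\ref{ac}), $X'=U_\alpha X$ is typical for almost every $X\in\Omega$. Its potentials $\varphi_y+Vq(y)$ have the same empirical distribution as the $\varphi_y$. Suppose that this distribution has an atom of mass $m$ at $a$. Then $\varphi_y=a-Vq(y)$ with frequency $m$.

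But $Vq(y)$ tends to zero and is non-zero off a set of density zero. So $0<|\varphi_y-a|<\eta$ has frequency at least $m$ for every $\eta>0$, which forces $m=0$. By Step 4 this applies to almost every $X$.
\end{proof}

The second proposition gives the selection rules.

\begin{proposition}\label{sel}
In every limit state and for $q_0=1$,
\begin{equation}\label{gd}
g_q=g_{-q}=B^{-1}\,\PP(|\theta|\le B/2,\ D=q).
\end{equation}
This vanishes if $q$ is charged. For $d=3$ it also vanishes if $q$ has a dipole moment.
\end{proposition}

\begin{proof}
Work on the event in (\ref{gd}). By Liouville's theorem, $\Phi^1=\Phi^0+v*q+u$ with a constant $u$. At $\eps_0=\theta$, let $a=a_q\ge0$, and let $a'\ge0$ be the energy of $-q$ in $X^1$. From (\ref{om}), with $W$ as above and $y$ large,
\begin{equation}\label{shift}
a+a'=-Qu,\qquad\omega_{\tau_yq}(X^1)=\omega_{\tau_yq}(X^0)+W(y)+Qu .
\end{equation}
Let $\omega_\infty=\liminf_{|y|\to\infty}\omega_{\tau_yq}(X^0)$. Stability of $X^1$ gives $\omega_\infty\ge a+a'$.

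If $\theta<B/2$, then $X^0$ is typical for almost every $\eps_0\in(\theta,B/2)$. The energy of $q$ then recurs approximately with positive frequency, so $\omega_\infty\le a+\eps_0-\theta$. Hence $a'=0$ and $a=\omega_\infty$.

If in addition $\theta=-B/2$, the energy of $q$ evaluated at $\eps_0=-B/2$ equals $\omega_\infty$. For $|q|\ge2$ this fixes another $\eps_y$ in terms of $\mathcal F_y$, and so has probability zero. For $|q|=1$ it fixes $\varphi_0$ at a translation-invariant value, which has probability zero by Proposition~\ref{soft}.

Exchanging $X^0$ and $X^1$ excludes $\theta=B/2$ and gives $a=0$. Thus $|\theta|<B/2$ and $a=a'=Qu=0$. Together with (\ref{g}) and Lemma~\ref{weg}(a) this proves (\ref{gd}).

Since $a=0$, (\ref{cav}) gives
\[
\PP(\omega_q<\delta\,|\,\mathcal F_0)\ge\frac\delta B\,\PP(D=q,\ -B/2<\theta<B/2-\delta,\ \eps_0>\theta\,|\,\mathcal F_0).
\]
So $X^0$ almost surely lies in some $G_\kappa$, and this event has positive frequency in $X^0$.

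If $Q\ne0$, then $u=0$. The typical states $X^0$ and $X^1$ then have the same ergodic law, so $G_\kappa$ has positive frequency in $X^1$ too. However, (\ref{shift}) gives $\omega_{\tau_yq}(X^1)\ge W(y)\sim Q^2/|y|$. This contradicts Lemma~\ref{dep}.

If $d=3$, $Q=0$ and the dipole moment is non-zero, then $-W(y)\ge\text{const}\,|y|^{-3}$ far out in a cone around that moment. By (\ref{shift}), $\omega_{\tau_yq}(X^0)\ge-W(y)$. This again contradicts Lemma~\ref{dep}.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Each class $[q]$ has $|q|$ members containing the origin. Hence (\ref{gd}) shows that the two expressions for $\gamma(\PP)$ agree. By Proposition~\ref{sel}, contributing droplets have at least two sites, and at least four if $d=3$. This gives the upper bounds on $\gamma$. Proposition~\ref{soft} gives $\gamma>0$. It remains to prove
\begin{equation}\label{free}
f(0)-f(T)=\tfrac12\gamma T^2+o(T^2).
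\end{equation}
Concavity of $f$ then yields $s=\gamma T+o(T)$ and $e(T)-f(0)=\frac12\gamma T^2+o(T^2)$, and (\ref{cdef}) yields $c=\gamma T+o(T)$.

\emph{Lower bound.} Fix a limit state, a finite set of classes with $g_q>0$, and large numbers $m$ and $r$. Fix also $T$, which is unrelated to the temperatures defining the limit state.

In a sample $n$ from the defining sequence, select the moves of these classes with $\omega_q<mT$ which have no other such move within distance $r$. Perform them independently, with probabilities $1/(1+e^{\omega_q/T})$. By the Gibbs variational principle, the free energy at temperature $T$ is at most
\[
H(n)-T\sum_q\ln(1+e^{-\omega_q/T})+\frac12\sum_{q\ne q'}\Bigl|\sum_xq'_xVq(x)\Bigr|,
\]
with sums over the selected moves. Along the sequence, $\EE H(n)/N\to f(0)$.

By Proposition~\ref{sel}, the interactions between the moves decay at least as $|y|^{-3}$ for $d\le2$, and as $|y|^{-5}$ for $d=3$. They are summable, so the limit can be taken term by term. By Lemma~\ref{weg}(b), they contribute $O(m^2T^2/r)$ per site, and the distance condition loses only $O(m^2r^dT^3)$. Using (\ref{g}),
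\[
\liminf_{T\to0}\frac{f(0)-f(T)}{T^2}\ge\sum g_q\int_0^m\ln(1+e^{-x})\,dx-O(m^2/r).
\]
Let $r\to\infty$, then $m\to\infty$, and then exhaust the classes. The integral tends to $\pi^2/12$, so the left side is at least $\gamma(\PP)/2$.

\emph{Upper bound.} Let $s_L(T)$ be the averaged entropy per site. We show that
\begin{equation}\label{ent}
\limsup s_L(T)/T\le\gamma(\PP)
\end{equation}
along a sequence defining $\PP$.

Order the sites at random. By the chain rule, $s_L$ is at most the averaged conditional entropy of $n_0$ given $n_A$, where $A$ consists of the earlier sites within distance $r$. This entropy is at most $S_2(\mu(n_0=1))$, with $S_2$ the binary entropy. The integral of the latter over all real $\eps_0$ is $\pi^2T/3$. Its integral over $[-B/2,B/2]$ is $o(T)$ if $|\theta|>B/2+\eta$, for any fixed $\eta>0$.

By (\ref{db}), $\mu^0$ and $\mu^1$ restricted to $A$ concentrate on $n^0_A$ and $n^1_A$, in probability. If these differ, $n_A$ determines $n_0$ up to an error probability which tends to zero uniformly in $\eps_0$. By Fano's inequality and dominated convergence, the integral of the conditional entropy is then $o(T)$. Hence
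\[
\limsup\frac{s_L(T)}T\le\frac{\pi^2}{3B}\,\PP(|\theta|\le B/2,\ A\cap\supp D=\emptyset).
\]
The last condition says that the origin comes first among the sites of $D$ within distance $r$. Its conditional probability tends to $1/|D|$ as $r\to\infty$. This proves (\ref{ent}).

Now take $L=\lceil T^{-5}\rceil$. By Lemma~\ref{tl},
\[
f(0)-f(T)=\int_0^Ts_L(t)\,dt+o(T^2).
\]
Since $t\ln L\to0$ for $t\le T$, (\ref{ent}) and extraction of subsequences give $s_L(t)/t\le\gamma+o(1)$ uniformly in $0<t\le T$. This completes the proof of (\ref{free}).
\end{proof}

\begin{proof}[Proof of Theorem 2]
Choose $T\to0$ and $L\to\infty$ so that $\limsup c_{\rm SPH}/T$ is attained. Let $\PP$ be a limit of the corresponding ground states. Share the contribution of each hop equally among its sites, and consider the origin. We treat $n_0=0$; the other case is symmetric.

A two-site hop of length at most $r$ has energy $a_q+\eps_0-\theta$. Integrate over $\eps_0$ and use $\int_0^\infty c_2=\pi^2/6$. Its share divided by $T$ has upper limit at most
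\[
\frac{\pi^2}{12B}\,\PP(a_q=0,\ |\theta|\le B/2)=\frac{\pi^2}{12}\,g_q .
\]

Let $a_*$ be the value of $a_q$ for the one-site move. A longer hop has $a_q\ge\max(0,a_*-1/r)$, because emptying its other site costs a non-negative energy and the attraction is at most $1/r$. The origin takes part in at most one hop of the family, and $c_2$ has an integrable decreasing majorant on $[0,\infty)$. So all longer hops and the one-site move together add at most
\[
C\,\PP(a_*\le1/r,\ |\theta|\le B/2).
\]
By Lemma~\ref{weg}(a) and Proposition~\ref{sel}, this tends to zero as $r\to\infty$. Consequently,
\[
\limsup_{T\to0}\frac{c_{\rm SPH}(T)}T\le\frac{\pi^2}6\sum_{[q]:\,|q|=2}g_q .
\]
For $d=3$ the right side vanishes by Proposition~\ref{sel}. For $d=1,2$ it is strictly less than $\gamma(\PP)\le\gamma$ by Proposition~\ref{soft}. Theorem~1 completes the proof.
\end{proof}

The question raised by M\"obius {\sl et al}.\ (2001) thus has a positive answer: the linear law does return. Without interaction its coefficient is $\pi^2/3B$. The Coulomb interaction, however weak compared with $B$, lowers it by a factor of at least two, and of at least four for $d=3$. The laws $T/|\ln T|^{1/2}$ and $T^{3/2}$ can hold for this model only at intermediate temperatures.

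The proof gives no numerical lower bound on $\gamma$ and no estimate of the temperature at which the linear law sets in. Both may be very small. It controls the specific heat in the averaged sense of (\ref{cdef}). It does not cover the random-position model, since the cancellation of multipole moments uses the lattice.

By Proposition~\ref{soft}, the sum in (\ref{gam}) does not terminate at any finite number of particles. In three dimensions, single-particle hops are absent from it altogether.

\begin{center}
{\sl References}
\end{center}

\begin{description}
\item Aizenman, M., and Wehr, J., 1990, {\sl Commun.\ Math.\ Phys.}, {\bf 130}, 489.
\item Anderson, P.W., Halperin, B.I., and Varma, C.M., 1972, {\sl Phil.\ Mag.}, {\bf 25}, 1.
\item Baranovskii, S.D., Shklovskii, B.I., and Efros, A.L., 1980, {\sl Sov.\ Phys.\ JETP}, {\bf 51}, 199.
\item Conlon, J.G., Lieb, E.H., and Yau, H.-T., 1988, {\sl Commun.\ Math.\ Phys.}, {\bf 116}, 417.
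\item Efros, A.L., 2000, arXiv:cond-mat/0011093.
\item Efros, A.L., and Shklovskii, B.I., 1975, {\sl J.\ Phys.\ C}, {\bf 8}, L49.
\item Efros, A.L., Skinner, B., and Shklovskii, B.I., 2011, arXiv:1105.1712.
\item Furstenberg, H., 1981, {\sl Recurrence in ergodic theory and combinatorial number theory}, (Princeton: Princeton University Press), Chapter 1.
\item Graf, G.M., and Schenker, D., 1995, {\sl Commun.\ Math.\ Phys.}, {\bf 174}, 215.
\item Minami, N., 1996, {\sl Commun.\ Math.\ Phys.}, {\bf 177}, 709.
\item M\"obius, A., Thomas, P., Talamantes, J., and Adkins, C.J., 2001, {\sl Specific heat of the Coulomb glass}, arXiv:cond-mat/0111012.
\item Monthus, C., and Le Doussal, P., 2004, arXiv:cond-mat/0407289.
\item M\"uller, M., and Pankov, S., 2007, {\sl Phys.\ Rev.\ B}, {\bf 75}, 144201.
\item Newman, C.M., and Stein, D.L., 2022, {\sl Phys.\ Rev.\ E}, {\bf 105}, 044132 (arXiv:2110.11229).
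\item Phillips, W.A., 1972, {\sl J.\ Low Temp.\ Phys.}, {\bf 7}, 351.
\item Shklovskii, B.I., and Efros, A.L., 1984, {\sl Electronic properties of doped semiconductors}, (Berlin: Springer).
\item Wegner, F., 1981, {\sl Z.\ Phys.\ B}, {\bf 44}, 9.
\end{description}

\end{document}
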